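\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[unicode]{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\opL}{\mathcal{L}}
\newcommand{\Ham}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\dil}{\mathfrak{D}}
\newcommand{\bx}{\boldsymbol{x}}
\newcommand{\bxi}{\boldsymbol{\xi}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\sg}{\mathsf{g}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\Wthr}{\varsigma_{\mathrm{wave}}}
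\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Op}{Op}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\title[Wave equation on quasi-contact manifolds]{Sharp $L^p$-bounds for the wave equation\\ on quasi-contact manifolds:\\ dimension four versus higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\opL$ be a sub-Laplacian on a compact quasi-contact manifold of dimension $d$. We determine, up to the endpoint, the least loss of derivatives for which fixed-time $L^p$-bounds for the wave equation hold for all such $\opL$. For $d=4$ this is the Euclidean loss $(d-1)|1/p-1/2|$, although an abnormal curve passes through every point and no symmetry is assumed. For every $d\geq 6$ it is $d|1/p-1/2|$. The larger loss is attained on every compact quasi-contact manifold of such dimension, at arbitrarily small times, by a sub-Laplacian whose tangent Carnot groups all have the Euclidean loss. Hence the local models do not determine the $L^p$-regularity of sub-Riemannian waves, even for equiregular structures of step two and corank one. The obstruction is a resonance between eigenvalues of the Levi form along abnormal curves. In the absence of low-order resonances we prove the Euclidean bounds in all dimensions.
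\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Statement of the results}

Let $M$ be a compact connected manifold without boundary, of dimension $d\geq3$, and let $D\subseteq TM$ be a smooth field of hyperplanes. Locally $D=\ker\alpha$, and we assume that the Levi form $d\alpha|_D$ has the largest possible rank $2n$ at every point. Thus
\[
d=2n+1+k,\qquad k\in\{0,1\}.
\]
The distribution $D$ is called \emph{contact} if $k=0$ and \emph{quasi-contact} if $k=1$. In the second case the kernel of the Levi form is a line field, whose integral curves are the abnormal curves of $D$.

A smooth inner product on $D$ and a smooth positive measure on $M$ determine a sub-Laplacian $\opL=\nabla_D^*\nabla_D$. We set $\|f\|_{L^p_s}=\|(1+\opL)^{s/2}f\|_p$ and ask for which $p\in[1,\infty]$ and $s\geq0$ the solutions of $\partial_t^2U=-\opL U$ satisfy
\begin{equation}\label{eq:cauchy}
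\|U(t)\|_p\lesssim_{p,s,t}\|U(0)\|_{L^p_s}+\|\partial_tU(0)\|_{L^p_{s-1}}.
\end{equation}
A scale-invariant, spectrally localised form of this inequality is
\begin{equation}\label{eq:sploc}
\sup_{0<|t|\leq t_0}\|\exp(it\sqrt\opL)\,\chi(|t|\sqrt\opL/\lambda)\|_{p\to p}\lesssim_{p,s,\chi,t_0}\lambda^s,\qquad\lambda\geq1,
\end{equation}
for all $\chi\in C_c^\infty(0,\infty)$ and $t_0>0$. As in \cite{MM1}, the \emph{wave threshold} $\Wthr(\opL)$ is the infimum of the $s$ for which \eqref{eq:sploc} holds with $p=1$.

For elliptic operators the critical exponent is $s=(d-1)|1/p-1/2|$. This is due to Miyachi and Peral \cite{Mi,Pe} on $\RR^d$, and to Seeger, Sogge and Stein \cite{SSS} on compact manifolds. By \cite[Theorem 1.1]{MMNG}, no sub-Laplacian satisfies \eqref{eq:sploc} with a smaller exponent, so that $\Wthr(\opL)\geq(d-1)/2$. Equality was proved on the Heisenberg groups $H_n$ by M\"uller and Stein \cite{MSt}, on groups of Heisenberg type by M\"uller and Seeger \cite{MSe}, and on M\'etivier groups by Martini and M\"uller \cite{MM1}. Equality can fail on two-step groups with a larger second layer: the threshold is $d/2$ on the free group with three generators \cite{MM3,WYZ}. See \cite{Ya} for related counterexamples concerning spectral multipliers.

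The paper \cite{MM1} proposes the extension of the sharp bounds to sub-Laplacians without symmetries. As a step in this direction, its sequel \cite{MM2} proves that $\Wthr=(d-1)/2$ on direct products of M\'etivier groups and abelian groups. This class contains the tangent Carnot groups of all quasi-contact manifolds. One may therefore expect the Euclidean threshold on the manifolds themselves. We show that this is correct in dimension four and in no higher dimension. The contact case requires no additional work, and we include it in the statement.

\begin{thm}\label{thm:main}
Let $D$ be a contact or quasi-contact distribution on $M$. As $\opL$ ranges over the sub-Laplacians associated with $D$,
\[
\max_{\opL}\Wthr(\opL)=\begin{cases}(d-1)/2&\text{if $d=4$ or $d$ is odd},\\ d/2&\text{if $d\geq6$ is even}.\end{cases}
\]
\end{thm}

This summarises two more precise results. By means of the inner product, the Levi form at a point becomes a skew-symmetric endomorphism of $D$. Write its nonzero eigenvalues as $\pm i\omega_1,\dots,\pm i\omega_n$. The \emph{frequencies} $\omega_j>0$ are determined up to a common factor. We call $\opL$ \emph{nonresonant} if the number of distinct frequencies is constant on $M$ and, at every point,
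\[
\omega_a+\omega_b\neq\omega_c\qquad\text{for all }a,b,c\in\{1,\dots,n\}.
\]
This holds automatically when $n=1$, and in particular when $d=4$.

\begin{thm}\label{thm:upper}
Let $p\in[1,\infty]$. The estimate \eqref{eq:sploc} holds, and \eqref{eq:cauchy} holds for every $t\in\RR$, in each of the following cases.
\begin{enumerate}[label=(\roman*)]
\item $\opL$ is arbitrary and $s>d|1/p-1/2|$.
\item $\opL$ is nonresonant or $D$ is contact, and $s>(d-1)|1/p-1/2|$.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:lower}
Let $D$ be quasi-contact and $d\geq6$. There is a sub-Laplacian $\opL$ associated with $D$ for which \eqref{eq:cauchy} fails whenever $t\in(0,1)$ is rational, $p\in[1,\infty]$ and $0\leq s<d|1/p-1/2|$.
\end{thm}

In a suitable chart, the operator in Theorem \ref{thm:lower} is an arbitrarily small smooth perturbation of the isotropic left-invariant sub-Laplacian on $\RR\times H_n$. By \cite[Theorem 1.1]{MM2}, each of its tangent groups has threshold $(d-1)/2$. So the additional loss cannot be detected on the local models.

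We do not treat the endpoint values of $s$, and we do not determine $\Wthr(\opL)$ for each individual resonant $\opL$.

\subsection{Some heuristics}

Consider the part of a point source with horizontal frequency $\lambda$ and vertical frequency $T\lambda$, where $1\ll T\lesssim\lambda$. Its $L^2$-norm is about $(\lambda^dT)^{1/2}$. The corresponding geodesics move like charged particles in a magnetic field of strength $T$. They stay within $1/T$ of an abnormal curve and rotate around it with angular velocities proportional to $T\omega_j$. The wave thus lives in a tube of volume $T^{-2n-1}$, and the Cauchy--Schwarz inequality bounds its $L^1$-norm by
\begin{equation}\label{eq:heur}
\lambda^{d/2}T^{-n}.
\end{equation}
This is at most $\lambda^{(d-1)/2}$ if $T\geq\lambda^{1/2}$. For smaller $T$ one needs to know how much of the tube is occupied by the wave front.

In the nonresonant case, the actions of the fast rotations are adiabatic invariants. Nearby geodesics then separate by a factor of at most $T$, and only in a few directions. Suppose instead that two frequencies merge along an abnormal curve and then split again, with different eigenspaces. The new actions depend on the old angles, and these depend very sensitively on the old actions. Each such event stretches the wave front by a further factor $T$, as in the kicked top of \cite{HKS}. After $m$ events the front has about $T^m$ sheets of thickness $1/\lambda$. They fill the tube when $T$ is about $\lambda^{1/m}$, and then \eqref{eq:heur} is essentially attained. Letting $m\to\infty$ gives the exponent $d/2$. Two frequencies are needed for this, which explains the condition $d\geq6$.

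\subsection{Sketch of the proof}

In Section \ref{s:prelim} we pass to coordinates along an abnormal curve. As in \cite{MM1}, we separate an elliptic region (Section \ref{s:elliptic}) and decompose the rest according to the ratio $T$. The bound \eqref{eq:heur} is proved in Section \ref{s:tube} by commuting the equation with infinitesimal automorphisms of $D$. This is an instance of the vector field method \cite{Kl}, and it replaces the weighted Plancherel estimates used on groups \cite{He,MM1}.

For $T$ below $\lambda^{1/2}$ we use the rescaling to time $T$ from \cite{MM1}, but we do not construct a parametrix. Section \ref{s:flow} carries out one step of classical averaging \cite{AKN} for the geodesic flow; related normal forms in dimensions three and four appear in \cite{CHT,Sa}. In Section \ref{s:packets} we use wave packets in the spirit of \cite{SSS,Sm}. We cut each packet further by the spectral calculus of the quantised averaged momenta. Commutator estimates show that the resulting pieces do not spread.

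Section \ref{s:lower} contains the counterexample. We let the metric depend on parameters in such a way that the wave becomes a Euclidean Fourier integral in these parameters. Its sheets are then pairwise transversal, and an overlap argument in the style of \cite{Co} gives the lower bound. The theorems are deduced in Section \ref{s:proofs}. One Hessian computation is deferred to Section \ref{s:hessian}.

\subsection{Notation}

The symbols $\lesssim$ and $\simeq$ have their usual meaning, and $A\lessapprox B$ means $A\lesssim_\delta\lambda^\delta B$ for every $\delta>0$. A function is \emph{negligible} if its $L^2$-norm is $O(\lambda^{-N})$ for every $N$. We identify $\RR^{2n}$ with $\CC^n$ and write $J$ for multiplication by $i$. Points and covectors of $\RR^d=\RR^k\times\RR^{2n}\times\RR$ are written
\[
\bx=(z,x,u),\qquad\bxi=(\sigma,\xi,\mu),\qquad\text{and we set}\quad\zeta=\xi+\mu Jx/2.
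\]
When $k=0$, the variables $z$ and $\sigma$ are to be replaced by $0$.

\section{Preliminaries}\label{s:prelim}

\subsection{Functional calculus}

Let $Q=d+1$. Sub-Riemannian balls of bounded radius $r$ have measure $\simeq r^Q$, and waves propagate with speed at most one \cite{Me}. The heat kernel satisfies Gaussian bounds \cite{JS}. Consequently (see, e.g., \cite{DOS}), for even Schwartz functions $F$ and fixed $r_0$, the quantity
\begin{equation}\label{eq:fc}
\sup_{0<r\leq r_0}\Big(\|F(r\sqrt\opL)\|_{1\to1}+r^{Q/2}\|F(r\sqrt\opL)\|_{1\to2}\Big)
\end{equation}
is bounded by a Schwartz seminorm of $F$.

\subsection{Local models}

On $G=\RR^k\times H_n\cong\RR^d$ we use the dilations $\dil_r\bx=(rz,rx,r^2u)$ and the left-invariant vector fields
\[
V_0=\partial_z\quad(\text{if }k=1),\qquad V_j=\partial_{x_j}+\tfrac12(Jx)_j\partial_u\quad(1\leq j\leq2n).
\]
Fix $t_0\geq1$.

\begin{lem}\label{lem:charts}
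There is $c>0$ such that, for each $o\in M$, there is a local diffeomorphism $\kappa_o:\{|z|<4t_0,\ |x|<c,\ |u|<c\}\to M$ with the following properties. It maps $0$ to $o$, and the pull-back of $D$ is spanned by the $V_j$. If $k=1$, then on the axis $\{x=0,u=0\}$ the field $V_0$ has unit length and is orthogonal to the other $V_j$. All derivatives of $\kappa_o$ and of its local inverses are bounded uniformly in $o$.
\end{lem}

\begin{proof}
For $k=0$, compose finitely many Darboux charts with left translations. Let $k=1$. The flow of a unit section of the kernel of the Levi form preserves $D$; we pass to a double cover if necessary. On a transversal hypersurface, $D$ induces a contact structure. Darboux coordinates $(x,u)$ on it, followed by the flow for time $z$, give a local diffeomorphism under which $D$ is spanned by the $V_j$. Finitely many such maps, composed with left translations, give one centred at each $o$. Orthogonality on the axis is achieved by a substitution $z\mapsto z+\langle l(z),x\rangle$, which preserves the span of the $V_j$.
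\end{proof}

Let $o\in M$, $0<t\leq t_0$ and $\kappa=\kappa_o\circ\dil_t$. The measure of $M$ pulls back to $t^Q\varrho\,d\bx$ with $\varrho\simeq1$. On a box $\cB=\{|z|<3,\ |x|<c',\ |u|<c'\}$, with $c'$ small, we pull back $t^2\opL$. We extend it to a sub-Laplacian on $G$ that equals $-\sum V_j^2$ outside a slightly larger box, and conjugate by $\varrho^{1/2}$. The result is a nonnegative operator
\[
L=-\sum_{i,j}V_i\,\sg^{ij}\,V_j+b_0
\]
on $L^2(\RR^d)$. Its coefficients are real and bounded in $C^\infty$, the matrix $(\sg^{ij})$ is uniformly positive definite, and $\sg^{00}\leq2$. Up to the end of Section \ref{s:packets}, all constants are independent of $o$ and $t$.

By \cite{RS}, for smooth $g$ supported in a fixed compact set and $N\in\NN$,
\begin{equation}\label{eq:RS}
\|(1+L)^{N/2}g\|_2\simeq_N\sum_{|\alpha|\leq N}\|V^\alpha g\|_2,
\end{equation}
where $V^\alpha$ denotes a product of $|\alpha|$ of the $V_j$. The constants are uniform because \eqref{eq:RS} is stable under small smooth changes of the coefficients, and these range in a precompact set.

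For $g$ supported in $\cB$, let $\kappa_*g$ be $t^{-Q}$ times the sum of $\varrho^{-1/2}g$ over the fibres of $\kappa$. The fibres have bounded cardinality, so
\[
t^2\opL\kappa_*g=\kappa_*Lg,\qquad\|\kappa_*g\|_1\lesssim\|g\|_1,\qquad\|\kappa_*g\|_2\lesssim t^{-Q/2}\|g\|_2.
\]
Fix $\Theta\in C_c^\infty(\cB\cap\{|z|<1\})$ equal to $1$ near the origin, and set
\[
\cN(f)=\|\cos(t\sqrt\opL)\,\kappa_*(\Theta f)\|_{L^1(M)}.
\]

\begin{lem}\label{lem:transplant}
If $U\in C_c^\infty([0,1]\times\cB)$ and $\partial_\tau U(0)=0$, then
\[
\cN(f)\lesssim\|U(1)\|_1+\|U(0)-\Theta f\|_2+\sup_{\tau\in[0,1]}\|(\partial_\tau^2+L)U(\tau)\|_2.
\]
In particular, $\cN(f)\lesssim\|f\|_2$.
\end{lem}

\begin{proof}
By Duhamel's formula, the $L^2$-norm of $\cos(t\sqrt\opL)\kappa_*(\Theta f)-\kappa_*U(1)$ is at most $Ct^{-Q/2}$ times the sum of the last two terms. This function is supported in a ball of radius $O(t)$. Apply the Cauchy--Schwarz inequality.
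\end{proof}

\subsection{Reduction to frequency-localised data}

We consider functions $f$ with
\begin{equation}\label{eq:data}
\widehat f=a\circ\dil_{1/\lambda},\qquad\text{$a$ in a bounded subset of }C_c^\infty(\RR^d\setminus\{0\}).
\end{equation}

\begin{prp}\label{prp:reduction}
Let $0<s<d$. Suppose that, for every $t_0$, we have $\cN(f)\lesssim\lambda^s$ for all large $\lambda$ and all $f$ as in \eqref{eq:data}. Then \eqref{eq:sploc} holds with $p=1$.
\end{prp}

\begin{proof}
By complex conjugation we may assume $t>0$. Let $\psi$ be an even Schwartz function without zeros on $\supp\chi$, whose Fourier transform is supported in a small neighbourhood of $0$. By finite propagation speed,
\[
\psi(t\sqrt\opL/\lambda)\delta_o=\kappa_*(\lambda^Q\Phi\circ\dil_\lambda),
\]
where $\Phi$ is supported in a small ball on which $\Theta=1$. By \eqref{eq:fc} and \eqref{eq:RS} at the scale $t/\lambda$, the function $\Phi$ is bounded in $C_c^\infty$. Decompose $\widehat\Phi\circ\dil_{1/\lambda}$ dyadically with respect to the dilations. The piece at scale $2^j$, $j\geq1$, is $(1+2^j/\lambda)^{-d}$ times a function of the form \eqref{eq:data}, with $2^j$ in place of $\lambda$. Frequencies in a bounded set contribute $O(1)$ by Lemma \ref{lem:transplant}. Summing over $j$ and taking the supremum over $o$, we get
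\[
\|\cos(t\sqrt\opL)\,\psi(t\sqrt\opL/\lambda)\|_{1\to1}\lesssim\lambda^s.
\]
Since $\chi$ vanishes on the negative half-line,
\[
\exp(it\sqrt\opL)\chi(t\sqrt\opL/\lambda)=\frac1\pi\int\widehat{\chi/\psi}(\tau)\,\cos\big(t(1+\tau/\lambda)\sqrt\opL\big)\,\psi(t\sqrt\opL/\lambda)\,d\tau.
\]
For $\lambda\geq2$ and $|\tau|\leq\lambda/2$ we use the bound just proved. Otherwise \eqref{eq:fc} gives a bound that is polynomial in $|\tau|$, which suffices.
\end{proof}

\section{The elliptic region}\label{s:elliptic}

Let $f$ be as in \eqref{eq:data}, and let $T_0$ be a large constant, to be fixed in Section \ref{s:flow}. By a smooth dyadic partition in $\mu$ we write
\begin{equation}\label{eq:split}
f=f_{\mathrm{ell}}+\sum_Tf_T,
\end{equation}
where $T$ is dyadic and $T_0\leq T\lesssim\lambda$. Here $|\mu|\leq T_0\lambda$ on the Fourier support of $f_{\mathrm{ell}}$, and
\begin{equation}\label{eq:fT}
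\widehat{f_T}(\bxi)=a_T\Big(\frac\sigma\lambda,\frac\xi\lambda,\frac\mu{T\lambda}\Big),\qquad\|f_T\|_2\lesssim(\lambda^dT)^{1/2},
\end{equation}
with $a_T$ bounded in $C_c^\infty(\{\mu\neq0\})$. If $\lambda$ is large and $T\leq\lambda^{1/2}$, then $a_T$ is supported in a fixed compact set $K_0\subseteq\{(\sigma,\xi)\neq0,\ \mu\neq0\}$.

\begin{prp}\label{prp:elliptic}
For large $\lambda$, we have $\cN(f_{\mathrm{ell}})\lesssim\lambda^{(d-1)/2}$.
\end{prp}

\begin{proof}
If $t$ is bounded below, we work with $P=t^2\opL$ on $M$. If $t$ is small, then $\kappa$ is injective on a fixed cube that contains the domain of influence of $\supp\Theta$ up to time $1$. We then extend the pulled-back operator from this cube to a nonnegative operator $P$ on a torus. In both cases the coefficients of $P$ range in a bounded subset of $C^\infty$.

The datum $g$ is an $L^1$-normalised bump at the Euclidean scale $1/\lambda$. Its frequencies have size $\lambda$ and lie in a cone where the square root $\Ham$ of the principal symbol satisfies $\Ham\gtrsim|\bxi|$. Along the flow of $\Ham$, the function $\Ham$ is constant and $|\dot\bxi|\lesssim|\bxi|$. So the relevant flow curves stay in a cone $\{\Ham\geq c|\bxi|\}$ for times $|\tau|\leq1$.

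Let $\Pi$ be a classical first-order pseudodifferential operator that is elliptic on $\{\Ham\leq c|\bxi|/4\}$ and smoothing on $\{\Ham\geq c|\bxi|/2\}$. Then $A=(P+\Pi^*\Pi)^{1/2}$ is classical and elliptic. By Egorov's theorem $\Pi^*\Pi\cos(\tau A)g$ is negligible, and hence so is $\cos(A)g-\cos(\sqrt P)g$. Finally, $e^{\pm iA}$ are Fourier integral operators of order $0$ associated with canonical graphs. By \cite{SSS}, such operators lose at most $(d-1)/2$ derivatives from the local Hardy space to $L^1$. Thus $\|\cos(A)g\|_1\lesssim\lambda^{(d-1)/2}$. Each of these estimates involves only finitely many derivatives of the coefficients, so it is uniform.
\end{proof}

\section{Localisation near the abnormal curves}\label{s:tube}

The following result does not require nonresonance.

\begin{prp}\label{prp:tube}
For all $T$ in \eqref{eq:split}, we have $\cN(f_T)\lessapprox\lambda^{d/2}T^{-n}$.
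\end{prp}

\begin{proof}
Fix $\delta>0$. If $T\leq\lambda^{2\delta}$, then $\cN(f_T)\lesssim\|f_T\|_2\lesssim\lambda^{d/2+d\delta}T^{-n}$. So let $T\geq\lambda^{2\delta}$. Split $f_T$ smoothly into $O(T)$ pieces, on each of which $\mu$ ranges in an interval of length $\simeq\lambda$. Each piece has the form
\[
g=e^{i\mu_0u}\lambda^d\Phi(\lambda\bx),\qquad|\mu_0|\simeq T\lambda\lesssim\lambda^2,
\]
with $\Phi$ bounded in the Schwartz class. Let $U(\tau)=\cos(\tau\sqrt L)(\Theta g)$ for $0\leq\tau\leq1$. It is smooth and supported in a fixed compact subset of $\{|z|<5/2\}$, because $\sg^{00}\leq2$.

Let $\Gamma$ denote any of the operators
\[
\tilde V_j=\partial_{x_j}-\tfrac12(Jx)_j\partial_u,\qquad\Gamma'=x\cdot\nabla_x+2u\partial_u,\qquad\Gamma''=\partial_u-i\mu_0.
\]
Applying any $V_j$ or $\Gamma$ to $\Theta g$ costs a factor $O(\lambda)$. Each commutator $[\Gamma,V_j]$ is a constant multiple of $V_j$. Hence the iterated commutators of $L$ with the operators $\Gamma$ have order at most two in the $V_j$, with coefficients bounded in $C^\infty$. Put
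\[
\mathcal E_N(U)=\sup_{0\leq\tau\leq1}\big(\|(1+L)^{(N+1)/2}U\|_2+\|(1+L)^{N/2}\partial_\tau U\|_2\big).
\]
The energy inequality and \eqref{eq:RS} give
\[
\mathcal E_N(\Gamma^\alpha U)\lesssim\lambda^{d/2+1+N+|\alpha|}+\sum_{|\alpha'|<|\alpha|}\mathcal E_{N+1}(\Gamma^{\alpha'}U).
\]
By induction on $|\alpha|$, any product of $N$ of the operators $V_j$ and $\Gamma$, applied to $U(\tau)$, has $L^2$-norm $O(\lambda^{d/2+1+N})$.

Now observe that
\[
(Jx)_j\partial_u=V_j-\tilde V_j,\qquad2u\partial_u=\Gamma'-\sum_{j\geq1}x_jV_j,\qquad i\mu_0=\partial_u-\Gamma''.
\]
Thus multiplication by $\mu_0x_j$ or $\mu_0u$ is a combination of the $V_j$ and $\Gamma$ with fixed polynomial coefficients. It follows that, for $|\alpha|\leq1$ and every $N$,
\[
\big\|(T|(x,u)|)^NV^\alpha U(\tau)\big\|_2\lesssim_N\lambda^{d/2+2}.
\]
We sum over the pieces. The function $\cos(\tau\sqrt L)(\Theta f_T)$ and its first horizontal derivatives are then negligible outside the tube $\{|z|<5/2,\ |(x,u)|\leq\lambda^\delta/T\}$. Multiply this function by a fixed cutoff in $C_c^\infty(\cB)$ that equals $1$ near the tube, and apply Lemma \ref{lem:transplant}. By the Cauchy--Schwarz inequality,
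\[
\cN(f_T)\lesssim(\lambda^\delta/T)^{(2n+1)/2}(\lambda^dT)^{1/2}\leq\lambda^{d/2+d\delta}T^{-n}.\qedhere
\]
\end{proof}

\section{The geodesic flow}\label{s:flow}

In this section and the next, $\opL$ is nonresonant or $D$ is contact.

\subsection{Slow coordinates}

Let $\epsilon=1/T$. After the substitution $\bx\mapsto\dil_\epsilon\bx$, the relevant Hamiltonian $\Ham$ is given by
\[
\Ham^2=\sum_{i,j}\sg^{ij}(\epsilon z,\epsilon x,\epsilon^2u)\,\zeta_i\zeta_j,\qquad\zeta_0=\sigma.
\]
We must follow its flow up to time $T$. In this section and the next, $t$ denotes this rescaled time, and $\dot b=\{\Ham,b\}$.

We write $\bar z=\epsilon z$ and $\bar u=\epsilon u$, and call $(\bar z,x,\bar u,\bxi)$ the \emph{slow coordinates}. Let $S$ be the class of functions that are bounded, together with all their derivatives in the slow coordinates, uniformly in all parameters. In this section, $O(\epsilon^j)$ denotes an element of $\epsilon^jS$. Set
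\[
y=x+\mu^{-1}J\zeta,\qquad v=u-\tfrac12\langle Jy,x\rangle,\qquad\bar v=\epsilon v.
\]
The point $y$ is the centre of the fast rotation. Substituting $x=y-\mu^{-1}J\zeta$ gives the identity
\begin{equation}\label{eq:liouville0}
\bxi\cdot d\bx=\sigma\,dz+\mu\,dv-\frac\mu2\langle Jy,dy\rangle+\frac1{2\mu}\langle J\zeta,d\zeta\rangle.
\end{equation}
We work on a neighbourhood of the closure of
\[
\Omega=\{|\bar z|<2,\ \max_j|y_j|<C_2,\ |\bar v|<C_2,\ C_1^{-1}<\Ham<C_1,\ C_1^{-1}<|\mu|<C_1\},
\]
and put $\Sigma=\Omega\cap\{\Ham=1\}$. Let $\Omega_0$ be the union of $\{0\}\times K_0$ and its radial projection to $\{\Ham=1\}$. We fix $C_1$ so that $\Ham,|\mu|\in[2/C_1,C_1/2]$ on $\Omega_0$.

Regard $E=\Ham^2/2$ as a function of $(\bx,\sigma,\zeta)$. On $\Sigma$, Hamilton's equations read
\begin{gather*}
\dot z=\partial_\sigma E,\qquad\dot x=\nabla_\zeta E,\qquad\dot u=\tfrac12\langle Jx,\dot x\rangle,\\
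\dot\sigma=-\partial_zE,\qquad\dot\zeta=\mu J\dot x-\nabla_xE+\tfrac12\dot\mu Jx,\qquad\dot\mu=-\partial_uE.
\end{gather*}
In particular,
\begin{equation}\label{eq:drift}
\dot\mu=O(\epsilon^2),\qquad\dot y=-\mu^{-1}J\nabla_xE+O(\epsilon^2),\qquad\dot v=\frac{\langle\zeta,\dot x\rangle}{2\mu}+O(\epsilon).
\end{equation}
By homogeneity, if $T_0$ is large in terms of $C_2$, then throughout $\Omega$
\begin{equation}\label{eq:speeds}
|\dot{\bar z}|\leq\sqrt2\,\epsilon,\qquad|\dot y|+|\dot{\bar v}|\leq C_3\epsilon,\qquad|\dot\mu|\leq\frac{\epsilon}{2C_1},\qquad\dot\Ham=0,
\end{equation}
where $C_3$ does not depend on $C_2$. We fix $C_2$ large, and then $T_0$ large. Flow curves that start near $\Omega_0$ then stay in $\Omega$ for $|t|\leq T$, at distance $\gtrsim1$ from its boundary in the slow coordinates. We also require $T_0$ to be so large that $\dil_\epsilon$ maps a fixed slow neighbourhood of the spatial projection of $\Omega$ into $\cB$.

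\subsection{Averaging}

Functions on $\Sigma$ will be extended to $\Omega$ by homogeneity of degree $0$.

\begin{prp}\label{prp:averaging}
There are real functions $Y_1,\dots,Y_{n_*}\in S$ on $\Sigma$, with $n_*\leq d-2$, and a $\CC^n$-valued function $w\in S$, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item If $\bY=(\bar z,\bar v,Y_1,\dots,Y_{n_*})$, then on $\Sigma$
\[
\dot\bY=\epsilon F(\bY)+O(\epsilon^2),\qquad\dot y=O(\epsilon),\qquad\dot w_j=i\mu\,\omega_j(\bar z)w_j+O(\epsilon),
\]
where $F$ and the $\omega_j$ are real and bounded in $C^\infty$.
\item On $\Omega$ we have $\{Y_i,Y_j\}=O(\epsilon)$.
\end{enumerate}
\end{prp}

\begin{proof}
By Lemma \ref{lem:charts} and Taylor's formula,
\[
E=\tfrac12\sigma^2+\tfrac12\langle\sg_0(\bar z)\zeta,\zeta\rangle+\epsilon E_1+O(\epsilon^2),
\]
where $E_1$ is linear in $(x,\bar u)$ and quadratic in $(\sigma,\zeta)$. We substitute $x=y-\mu^{-1}J\zeta$ and $\bar u=\bar v+O(\epsilon)$. Then $E_1$ becomes a polynomial of degree at most $3$ in $\zeta$, with coefficients depending on $(\bar z,\bar v,y,\sigma,\mu)$. With the gradient now taken at fixed $y$, Hamilton's equations give
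\[
\dot\zeta=\mu J(\sg_0\zeta+\epsilon\nabla_\zeta E_1)+O(\epsilon^2),\qquad\dot\sigma=-\tfrac\epsilon2\langle\sg_0'\zeta,\zeta\rangle+O(\epsilon^2).
\]
Choose a symplectic matrix $\sM(\bar z)$ such that $w=\sM(\bar z)\zeta$ satisfies
\[
\langle\sg_0(\bar z)\zeta,\zeta\rangle=\sum_j\omega_j(\bar z)|w_j|^2.
\]
The $\omega_j$ are the frequencies along the axis. For $k=0$ this is Williamson's normal form of a single matrix. For $k=1$, the distinct eigenvalues of $J\sg_0$ are uniformly separated. Parallel transport of orthonormal frames in its eigenbundles then gives an $\sM$ that is bounded in $C^\infty$.

Write $\sM'\sM^{-1}w=J\nabla q(w)$, where $q$ is a real quadratic form, and put $C=\mu E_1+\sigma q$. With $\omega=\operatorname{diag}(\omega_j)$ and $\cR=\langle J\omega w,\nabla_w\rangle$, we obtain
\[
\dot w=\mu J\omega w+\epsilon J\nabla_wC+O(\epsilon^2),\qquad\dot\sigma=-\frac\epsilon2\sum_j\omega_j'|w_j|^2+\epsilon\cR q+O(\epsilon^2).
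\]
All the variables $\bar z,\bar v,y,\sigma,\mu$ move with speed $O(\epsilon)$. So $\dot b=\mu\cR b+O(\epsilon)$ for every smooth function $b$ of these variables and $w$. Set $\tilde\sigma=\sigma-\epsilon q/\mu$. On $\Sigma$ we have
\begin{equation}\label{eq:shell}
\tilde\sigma^2+\sum_j\omega_j|w_j|^2=1+O(\epsilon),
\end{equation}
and therefore, also by \eqref{eq:drift},
\begin{equation}\label{eq:slow}
\dot z=\tilde\sigma+O(\epsilon),\qquad\dot v=\frac{1-\tilde\sigma^2}{2\mu}+O(\epsilon),\qquad\dot{\tilde\sigma}=-\frac\epsilon2\sum_j\omega_j'|w_j|^2+O(\epsilon^2).
\end{equation}
If $k=0$, then $\tilde\sigma=0$, and the proposition holds with $n_*=1$ and $Y_1=\mu$.

Let $k=1$, and let $\omega_{(1)},\dots,\omega_{(\ell)}$ be the distinct frequencies. Let $w_{(a)}$ be the corresponding components of $w$, and put $I_a=|w_{(a)}|^2$ and $\cR_a=\langle Jw_{(a)},\nabla_w\rangle$. Then
\[
\dot I_a=-2\epsilon\cR_aC+O(\epsilon^2).
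\]
On a monomial in $w,\bar w$ of degree at most $3$, the operator $\cR_a$ acts as $i\gamma_a$, where $\gamma\in\ZZ^\ell$ and $\sum_a|\gamma_a|\leq3$. The operator $\cR$ acts as $i\sum_a\gamma_a\omega_{(a)}$. By nonresonance and the compactness of $M$, this sum is bounded away from zero unless $\gamma=0$. Hence $\cR_aC=\cR C_a$ for a real polynomial $C_a\in S$. The function $\tilde I_a=I_a+2\epsilon C_a/\mu$ then has derivative $O(\epsilon^2)$. We take
\[
(Y_1,\dots,Y_{n_*})=(\mu,\tilde\sigma,\tilde I_2,\dots,\tilde I_\ell),\qquad n_*=\ell+1\leq n+1\leq d-2.
\]
Eliminating $I_1$ from \eqref{eq:slow} by means of \eqref{eq:shell} proves (i).

For (ii), consider $\bar z,\sigma,\mu,I_1,\dots,I_\ell$ as functions on $\Omega$, given by their original formulas. Their mutual Poisson brackets are $O(\epsilon)$. Up to $O(\epsilon)$, the Hamiltonian $\Ham$ is a smooth function of them, and hence so are the $0$-homogeneous extensions of the $Y_j$.
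\end{proof}

Since $\sM$ is symplectic, $\langle J\zeta,d\zeta\rangle=\langle Jw,dw\rangle-2\epsilon q\,dz$. So \eqref{eq:liouville0} becomes
\begin{equation}\label{eq:liouville}
\bxi\cdot d\bx=\tilde\sigma\,dz+\mu\,dv-\frac\mu2\langle Jy,dy\rangle+\frac1{2\mu}\langle Jw,dw\rangle.
\end{equation}

\subsection{Functions adapted to a geodesic}

Let $\rho_t=(\bx^t,\bxi^t)$, $|t|\leq T$, be a flow curve in $\Sigma$ that starts near $\Omega_0$. We write $b^t=b(\rho_t)$ and $\cD=\partial_t+\{\Ham,\cdot\}$. Let $Z_t$ be the list of the real components of
\[
T(\bY-\bY^t),\qquad y-y^t,\qquad\exp\Big(-i\int_0^t\mu^\tau\omega_j^\tau\,d\tau\Big)(w_j-w_j^t).
\]
Let $\cM_t$ be the set of combinations of these functions with coefficients in $S$. Let $\cI_t$ be the set of $0$-homogeneous functions in $S$ that vanish at $\rho_t$.

The variables $(\bar z,\bar v,y,\tilde\sigma,\mu,w)$ embed $\Sigma$ as a uniformly smooth hypersurface. By Taylor's formula, $\cI_t\subseteq\cM_t$, and an element of $\cI_t$ that vanishes to second order at $\rho_t$ belongs to $\cI_t\cI_t$. Here and below, a product of two such sets denotes the set of finite sums of products. Finally, define on $\Sigma$
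\[
\phi_t=\tilde\sigma^t(z-z^t)+\mu^t(v-v^t)-\frac{\mu^t}2\langle Jy^t,y\rangle+\frac1{2\mu^t}\langle Jw^t,w\rangle.
\]

\begin{prp}\label{prp:adapted}
Uniformly in $|t|\leq T$, the following hold componentwise.
\begin{enumerate}[label=(\roman*)]
\item $\bx-\bx^t\in\cM_t$ and $\bxi^t\cdot(\bx-\bx^t)-\phi_t\in\cI_t\cI_t$.
\item $\cD Z_t\in\epsilon\cM_t$ and $\cD\phi_t\in\epsilon\,\cI_t\cM_t$.
\end{enumerate}
\end{prp}

\begin{proof}
(i). The differences $z-z^t$ and $v-v^t$ belong to the list $Z_t$, while $x$ and $u-v$ are in $S$. This gives the first claim. Since $\sigma^t-\tilde\sigma^t=O(\epsilon)$, the function $\bxi^t\cdot(\bx-\bx^t)-\phi_t$ is in $S$. By \eqref{eq:liouville}, it vanishes to second order at $\rho_t$.

(ii). The first claim follows by subtracting the equations of Proposition \ref{prp:averaging} at $\rho_t$ from those at a general point. Indeed, $F(\bY)-F(\bY^t)$ and $\mu\omega_j-\mu^t\omega_j^t$ belong to $\epsilon\cM_t$, and a remainder $O(\epsilon^j)$ contributes an element of $\epsilon^j\cI_t$.

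For the second claim, \eqref{eq:slow} and Proposition \ref{prp:averaging} give
\begin{multline*}
\cD\phi_t=-\frac12\sum_j\omega_j'(\bar z^t)|w_j^t|^2(\bar z-\bar z^t)+\tilde\sigma^t(\tilde\sigma-\tilde\sigma^t)+\mu^t\Big(\frac{1-\tilde\sigma^2}{2\mu}-\frac{1-(\tilde\sigma^t)^2}{2\mu^t}\Big)\\
+\frac1{2\mu^t}\sum_j(\mu\omega_j-\mu^t\omega_j^t)\operatorname{Re}(w_j\overline{w_j^t})+O(\epsilon).
\end{multline*}
The explicit terms have the form $g_1(\bar z-\bar z^t)+g_2(\tilde\sigma-\tilde\sigma^t)+g_3(\mu-\mu^t)$ with $g_i\in S$. At $\rho_t$, the two contributions to $g_1$ cancel, and so do the two contributions to $g_2$. Moreover $g_3(\rho_t)=O(\epsilon)$ by \eqref{eq:shell}. Hence $\cD\phi_t=g+\epsilon g_0$, with $g\in\epsilon\,\cI_t\cM_t$ and $g_0\in S$.

The flow preserves the form $\bxi\cdot d\bx$, and this form is the differential of $\phi_t$ at $\rho_t$. Also $\phi_t(\rho_t)=0$. Therefore $\cD\phi_t$ vanishes to second order at $\rho_t$. The same is then true of $g_0$, so $g_0\in\cI_t\cI_t$.
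\end{proof}

\section{\texorpdfstring{$L^1$}{L1}-estimates via wave packets}\label{s:packets}

This section is devoted to the following estimate.

\begin{prp}\label{prp:packets}
Let $\delta>0$ and $T_0\leq T\leq\lambda^{1/2-\delta}$. Then $\cN(f_T)\lessapprox\lambda^{(d-1)/2}$.
\end{prp}

\subsection{Semiclassical set-up}

We set
\[
h=T/\lambda,\qquad r=T\lambda^{-1/2},\qquad R=\lambda^{\delta'},
\]
where $0<\delta'<\delta$ is arbitrary. Then $r^2=hT$, $T/r=r/h=\lambda^{1/2}$ and $Rr\to0$. The $L^1$-preserving rescaling by $\dil_\epsilon$ turns $f_T$ into
\[
f(\bx)=(2\pi h)^{-d}\int e^{i\bx\cdot\bxi/h}a_T(\bxi)\,d\bxi,\qquad\|f\|_2\lesssim h^{-d/2}.
\]
It turns $\lambda^{-2}L$ into a semiclassical differential operator $P$ with Weyl symbol $\Ham^2+O(h^2)$.

Let $\Op$ be the semiclassical Weyl quantisation and $\Psi=\Op(S)$. We refer to \cite{Zw} for this calculus. The class $\Psi$ is an algebra of uniformly $L^2$-bounded operators, and for $b,b'\in S$
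\begin{equation}\label{eq:calculus}
\begin{gathered}
\Op(b)\Op(b')-\Op(bb')\in h\Psi,\qquad\Op(b)^2-\Op(b^2)\in h^2\Psi,\\
\tfrac ih[\Op(b),\Op(b')]-\Op(\{b,b'\})\in h^2\Psi.
\end{gathered}
\end{equation}

A function $g$ of polynomially bounded norm is \emph{microlocalised} in an open set if $g-\Op(b)g$ is negligible for some $b\in S$ supported in that set, at distance $\gtrsim1$ from its boundary. Symbols defined near $\overline\Omega$ are multiplied by a fixed cutoff, equal to $1$ on $\Omega$, before they are quantised. Relations between operators are understood microlocally in $\Omega$. They are only applied to functions microlocalised there, so the errors are negligible.

Since $\Ham\simeq1$ on $\Omega$, the usual recursive construction gives a self-adjoint $A\in\Psi$, with compactly supported symbol equal to $\Ham+O(h^2)$ on $\Omega$, such that $A^2=P$ microlocally in $\Omega$.

\begin{lem}\label{lem:micro}
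If $g$ is microlocalised in a sufficiently small fixed neighbourhood of $\Omega_0$, then $g(t)=e^{-itA/h}g$ is microlocalised in $\Omega$, uniformly for $|t|\leq T$.
\end{lem}

\begin{proof}
We may assume $t\geq0$. Let $1-e_t$ be a product of one-variable cutoffs in $\bar z,\bar v,y_j,\mu,\Ham$, whose edges move outwards with the speeds in \eqref{eq:speeds}. We can arrange that $1-e_t$ is supported in $\Omega$ for $t\leq T$ and that $\Op(e_0)g$ is negligible. Then $e_t\geq0$, $\cD e_t\leq0$ and $\cD e_t\in\epsilon S$.

Let $\tilde e_t$ be another such function, equal to $1$ near $\supp e_t$. The derivative of $\|\Op(e_t)g(t)\|_2^2$ is the quadratic form of an operator with symbol $2e_t\cD e_t+O(h^2)$, essentially supported in $\supp e_t$. By the sharp G\aa rding inequality,
\[
\frac d{dt}\|\Op(e_t)g(t)\|_2^2\leq C(\epsilon h+h^2)\|\Op(\tilde e_t)g(t)\|_2^2+O(\lambda^{-\infty}).
\]
As $h\leq\epsilon$, integration over $[0,T]$ leaves a factor $O(h)$. We iterate along an arbitrarily long chain of such cutoffs and conclude that $\Op(e_t)g(t)$ is negligible.
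\end{proof}

Let $\Theta'$ be a cutoff in $(\bar z,x,\bar u)$ that equals $1$ near the projection of $\Omega$ and is supported in $\dil_T\cB$. By Lemma \ref{lem:micro}, the function $\Theta'\cos(\tau TA/h)f$ is annihilated by $\partial_\tau^2+\lambda^2P$ for $0\leq\tau\leq1$, up to a negligible error. Undoing the scaling and applying Lemma \ref{lem:transplant}, we get
\begin{equation}\label{eq:goal}
\cN(f_T)\lesssim1+\sum_\pm\|\Theta'e^{\pm iTA/h}f\|_1.
\end{equation}

\subsection{Localisation by commutators}

A \emph{system} $\bB$ is a finite list of operators in $h^{-1}\Psi$, each of which has weight $1$ or $2$. A \emph{word} is a product of members of $\bB$, and its weight is the sum of their weights. Let $\cA^N$ be the set of combinations of words of weight at most $N$, including the empty word, with left coefficients in $\Psi$. Since $[h^{-1}\Psi,\Psi]\subseteq\Psi$, we have $\cA^N\cA^{N'}\subseteq\cA^{N+N'}$.

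For $R'\geq1$, we say that $g$ is \emph{$R'$-localised} by $\bB$ if it is microlocalised in $\Omega$ and
\[
\|Wg\|_2\lesssim_N(R')^Nh^{-d/2}
\]
for all $N$ and all words $W$ of weight at most $N$.

\begin{lem}\label{lem:gronwall}
Let $K$ be self-adjoint, and let $e^{-itK}g$ be microlocalised in $\Omega$ for $|t|\leq T'\leq T$. Let $\bB_t$ be a time-dependent system such that
\[
\partial_tB+i[K,B]\in(T')^{-1}\cA^j
\]
for each member $B$ of weight $j$. If $g$ is $R'$-localised by $\bB_0$, then $e^{-itK}g$ is $R'$-localised by $\bB_t$ for $|t|\leq T'$.
\end{lem}

\begin{proof}
By the Leibniz rule, $\partial_tW+i[K,W]\in(T')^{-1}\cA^N$ for a word $W$ of weight at most $N$. Apply Gr\"onwall's inequality to the sum of $\|We^{-itK}g\|_2$ over these words.
\end{proof}

\subsection{Decomposition of the initial datum}

Let $\{\chi_\eta\}$ be a nonnegative $0$-homogeneous partition of unity adapted to cones of aperture $\simeq r$, with $O(r^{1-d})$ unit axes $\eta$. Let $f_\eta$ be the function obtained from $f$ by replacing $a_T$ with $a_T\chi_\eta$. Consider the system $\bB_\eta$ that consists of
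\[
r^{-1}\bx\ \text{ and }\ r^{-1}\Op(\bxi/|\bxi|-\eta)\quad(\text{weight }1),\qquad r^{-2}\eta\cdot\bx\quad(\text{weight }2).
\]
The amplitude $b=a_T\chi_\eta$ is supported in the cone and satisfies $|\partial^\alpha(\eta\cdot\nabla)^lb|\lesssim r^{-|\alpha|}$. On the Fourier side, each member of $\bB_\eta$ preserves these properties, since $h\leq r^2$. So $f_\eta$ is $1$-localised by $\bB_\eta$. It is microlocalised in every fixed neighbourhood of $\Omega_0$.

Next, introduce the self-adjoint operators
\[
K_j=r^{-1}T\Op(Y_j)=rh^{-1}\Op(Y_j),\qquad1\leq j\leq n_*.
\]
Let $\psi\geq0$ be a Schwartz function with $\supp\widehat\psi\subseteq[-1,1]$ and $\int\psi=1$, so that $\sum_{l\in\ZZ}\psi(\cdot-l)=1$. For $\nu\in\ZZ^{n_*}$ put
\[
f_{\eta,\nu}=\psi(K_{n_*}-\nu_{n_*})\cdots\psi(K_1-\nu_1)f_\eta.
\]
By the spectral theorem,
\begin{equation}\label{eq:orth}
f=\sum_{\eta,\nu}f_{\eta,\nu},\qquad\sum_{\eta,\nu}\|f_{\eta,\nu}\|_2^2\leq\|f\|_2^2.
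\end{equation}
As $\|K_j\|\lesssim\lambda^{1/2}$, the terms with $|\nu|>C\lambda^{1/2}$ have a negligible sum. We discard them.

\begin{lem}\label{lem:initial}
The function $f_{\eta,\nu}$ is microlocalised in every fixed neighbourhood of $\Omega_0$. It is $1$-localised by the system $\bB_{\eta,\nu}$ obtained from $\bB_\eta$ by adding the operators $K_j-\nu_j$ with weight $1$.
\end{lem}

\begin{proof}
For $|\tau|\leq1$, the operator $e^{i\tau K_j}$ quantises the flow of $Y_j$ for a time $O(r)$. So the first claim follows from Egorov's theorem and Fourier inversion.

By \eqref{eq:calculus} and Proposition \ref{prp:averaging}(ii),
\[
[K_i,K_j]\in r^2h^{-2}(\epsilon h+h^3)\Psi\subseteq\Psi.
\]
Since $[\Op(b),\bx]=-ih\Op(\nabla_{\bxi}b)$, the commutators of $K_j$ with the members of $\bB_\eta$ of weight $1$ are in $\Psi$ as well. By Euler's identity,
\[
i[K_j,r^{-2}\eta\cdot\bx]=r^{-1}\Op\big((\eta-\bxi/|\bxi|)\cdot\nabla_{\bxi}Y_j\big)\in\cA^1.
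\]

Suppose that $g$ is $1$-localised by $\bB_\eta$ together with $K_i-\nu_i$ for $i<j$. By Lemma \ref{lem:gronwall}, the same holds for $e^{i\tau K_j}g$ when $|\tau|\leq1$. By Fourier inversion it holds for $(K_j-\nu_j)^l\psi(K_j-\nu_j)g$, for every $l$. In any word, the commutation relations allow us to move the factors $K_j-\nu_j$ to the right. So $\psi(K_j-\nu_j)g$ is $1$-localised by the enlarged system, and induction on $j$ completes the proof.
\end{proof}

We now attach a geodesic to each significant piece. Define on $\Omega$
\[
\Delta_{\eta,\nu}=|\bx|^2+\big|\bxi/|\bxi|-\eta\big|^2+\sum_j(TY_j-r\nu_j)^2\in T^2S.
\]
We call $(\eta,\nu)$ \emph{admissible} if $f_\eta\neq0$ and $\Delta_{\eta,\nu}\leq R^2r^2$ at some point of $\Omega$.

\begin{lem}\label{lem:count}
There are $O(r^{1-d}(RT)^{n_*})$ admissible pairs. For all other pairs, $f_{\eta,\nu}$ is negligible.
\end{lem}

\begin{proof}
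For an admissible pair, $|TY_j(0,\eta)-r\nu_j|\lesssim TRr$ for each $j$. This gives the count.

Suppose that $\Delta_{\eta,\nu}\geq R^2r^2$ on $\Omega$. The Fefferman--Phong inequality \cite[Theorem 18.6.8]{Ho} states that $\Op(b)\geq-Ch^2$ if $0\leq b\in S$. We apply it to $T^{-2}(\Delta_{\eta,\nu}-R^2r^2)$ times a cutoff, and use the second relation in \eqref{eq:calculus}. Since $h^2T^2r^{-2}=r^2\leq1$, we obtain
\[
\sum_B\|Bg\|_2^2\geq(R^2-C)\|g\|_2^2-O(\lambda^{-\infty})
\]
for $g$ microlocalised in $\Omega$. Here $B$ runs over the members of $\bB_{\eta,\nu}$ of weight $1$. Iterating this $N$ times and using Lemma \ref{lem:initial} gives $\|f_{\eta,\nu}\|_2\lesssim_NR^{-N}h^{-d/2}$.
\end{proof}

\subsection{Propagation of the packets}

Let $(\eta,\nu)$ be admissible. By homogeneity there is $\rho_0\in\Sigma$, close to $\Omega_0$, with $\Delta_{\eta,\nu}(\rho_0)\leq R^2r^2$. For the flow curve $\rho_t$ starting there, let $\bB_t$ consist of
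\[
r^{-1}\Op(Z_t)\quad(\text{weight }1),\qquad r^{-2}\Op(\phi_t+\bxi^0\cdot\bx^0)\quad(\text{weight }2).
\]

\begin{lem}\label{lem:propagation}
For $|t|\leq T$, the function $e^{-itA/h}f_{\eta,\nu}$ is negligible outside the set
\begin{equation}\label{eq:plate}
\big\{\bx:|\bx-\bx^t|\leq R^2r,\ \ |\bxi^t\cdot(\bx-\bx^t)+\bxi^0\cdot\bx^0|\leq R^4r^2\big\}.
\end{equation}
\end{lem}

\begin{proof}
We first show that $f_{\eta,\nu}$ is $R$-localised by $\bB_0$. In this paragraph $\cA^N$ refers to $\bB_{\eta,\nu}$. If $b\in\cI_0$, then $|b(0,\eta)|\lesssim Rr$. Also $b-b(0,\eta)$ is a combination of the components of $\bx$ and $\bxi/|\bxi|-\eta$ with coefficients in $S$. Hence $r^{-1}\Op(b)\in\cA^1+R\Psi$. By the choice of $\rho_0$, the same holds for $z-z^0$, $v-v^0$ and $T(Y_j-Y_j^0)$ in place of $b$. Moreover $|\bxi^0-|\bxi^0|\eta|\lesssim Rr$, so Proposition \ref{prp:adapted}(i) gives
\[
r^{-2}\Op(\phi_0+\bxi^0\cdot\bx^0)\in\cA^2+R\cA^1+R^2\Psi.
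\]
The claim now follows from Lemma \ref{lem:initial}.

From here on $\cA^N$ refers to $\bB_t$. We have $\cI_t\subseteq S$, $\cM_t\subseteq TS$ and $hT=r^2$. So \eqref{eq:calculus} gives
\begin{equation}\label{eq:quant}
r^{-1}\Op(\cM_t)\subseteq\cA^1,\qquad r^{-2}\Op(\cI_t\cM_t)\subseteq\cA^2.
\end{equation}
For a time-dependent symbol $b\in TS$, it also gives
\[
\partial_t\Op(b)+\tfrac ih[A,\Op(b)]-\Op(\cD b)\in h^2T\Psi=\epsilon r^4\Psi.
\]
In view of Proposition \ref{prp:adapted}(ii) and Lemma \ref{lem:micro}, we may apply Lemma \ref{lem:gronwall} with $K=A/h$ and $T'=T$. Thus $e^{-itA/h}f_{\eta,\nu}$ is $R$-localised by $\bB_t$.

By Proposition \ref{prp:adapted}(i) and \eqref{eq:quant}, multiplication by $r^{-1}(\bx-\bx^t)$ is in $\cA^1$, and multiplication by $r^{-2}(\bxi^t\cdot(\bx-\bx^t)+\bxi^0\cdot\bx^0)$ is in $\cA^2$. Taking $N$th powers, we see that the $L^2$-norm outside \eqref{eq:plate} is $O(R^{-N}h^{-d/2})$ for every $N$.
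\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:packets}]
As $|\bxi^t|\simeq1$, the set \eqref{eq:plate} has measure $O(R^{2d+2}r^{d+1})$. The support of $\Theta'$ has measure $O(T^2)$, so negligible terms contribute $O(1)$ to \eqref{eq:goal}. We apply the Cauchy--Schwarz inequality in $\bx$ and then in $(\eta,\nu)$. By \eqref{eq:orth} and Lemmas \ref{lem:count} and \ref{lem:propagation},
\[
\cN(f_T)\lesssim1+R^{C}\,r^{(d+1)/2}\,(r^{1-d}T^{n_*})^{1/2}\,h^{-d/2}=1+R^C\lambda^{(d-1)/2}T^{(n_*+2-d)/2},
\]
where $C$ depends only on $d$. Since $n_*\leq d-2$ and $\delta'$ is arbitrarily small, the proof is complete.
\end{proof}

\section{Resonant sub-Laplacians}\label{s:lower}

We now assume that $k=1$ and $n\geq2$. The notation of Sections \ref{s:flow} and \ref{s:packets} is no longer in use.

\subsection{A family of operators}

Let $P_0$ be the identity of $\CC^n$. For $j\geq1$, let $P_j$ be the orthogonal projection onto the complex line through $(1,i^j,0,\dots,0)$. Regarding these as real matrices, we set
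\[
B_j=-\sum_{a,b=1}^{2n}(P_j)_{ab}V_aV_b.
\]
Let $B_j^\mu$ be the operator on $\RR^{2n}$ obtained by replacing $\partial_u$ with $i\mu$, $\mu>0$. Its Weyl symbol is $|P_j\zeta|^2$. It has pure point spectrum contained in $\mu\NN$, it commutes with $B_0^\mu$, and $0\leq B_j^\mu\leq B_0^\mu$. For $j\geq1$, the operators $B_j^\mu$ and $B_{j+1}^\mu$ do not commute.

Fix a small $\varepsilon_0>0$. For $j\geq1$ choose nonzero functions $a_j\in C_c^\infty(\RR)$ with
\[
a_j\geq0,\qquad\supp a_j\subseteq[2^{-j},\tfrac{11}{10}2^{-j}],\qquad\|a_j\|_{C^j}\leq\varepsilon_02^{-j}.
\]
For $\beta=(\beta_0,\beta_1,\dots)$ in the compact metrisable space $\mathcal P=[0,\varepsilon_0]^\NN$, define
\begin{equation}\label{eq:Lbeta}
L_\beta=B_0+\frac{1-\beta_0}{1+\sum_{j\geq1}\beta_ja_j(z)}\Big(-\partial_z^2+\sum_{j\geq1}a_j(z)B_j\Big).
\end{equation}
This is a smooth sub-Laplacian on $G$ for the measure $(1+\sum_{j\geq1}\beta_ja_j)\,d\bx$.

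By Lemma \ref{lem:charts} and a dilation, an open subset of $(M,D)$ can be identified with an arbitrarily large ball in $G$. We glue in a fixed metric and measure by a partition of unity. This gives sub-Laplacians $\opL_\beta$ on $M$, associated with $D$, that agree with $L_\beta$ on $\{|\bx|<100\}$. Their coefficients depend continuously on $\beta$ in the $C^\infty$ topology.

\begin{prp}\label{prp:lower}
Let $0<t<1$, $1\leq p<2$ and $0\leq s<d(1/p-1/2)$. Let $\mathcal O\subseteq\mathcal P$ be open and nonempty. There is no constant $C$ such that
\begin{equation}\label{eq:weak}
\|U(t)\|_1\leq C\big(\|U(0)\|_{L^p_s}+\|\partial_tU(0)\|_{L^p_{s-1}}\big)
\end{equation}
for all $\beta\in\mathcal O$ and all smooth solutions $U$ of the wave equation for $\opL_\beta$.
\end{prp}

The rest of the section contains the proof. Choose $j_0\geq2$ so that the number $c_0=\frac32\,2^{-j_0}/t$ lies in $[1/4,1/2)$. Fix a large even integer $m$, and put
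\[
\cJ=\{j_0,\dots,j_0+m-1\},\qquad\cJ_0=\{0\}\cup\cJ,\qquad z_0=\tfrac32\,2^{-j_0-m},\qquad\lambda=T^{m+6}.
\]
We shall let $T\to\infty$, and constants may depend on $m$ and $t$. Our wave starts at $z_0$ and moves to the right with speed about $c_0$. Up to time $t$, it crosses exactly the supports of the $a_j$ with $j\in\cJ$.

Fix $\beta^*\in\mathcal O$ with $0<\beta_j^*<\varepsilon_0$ for $j\in\cJ_0$. We vary only these $m+1$ coordinates, and so regard $\beta$ as a point of $\RR^{m+1}$. Products over $\cJ$ or $\cJ_0$ are ordered with the index increasing from left to right.

\subsection{The transmitted wave}

Define, for $j\in\cJ$,
\begin{gather*}
\varphi_0(y)=-t\sqrt{1+y},\qquad\varphi_j(y)=\int\big(\sqrt{1-a_j(z)y}-1\big)\,dz,\\
y_0^*=c_0^{-2}-1,\qquad y_j^*=\tfrac12(y_0^*+\beta_0^*)-\beta_j^*.
\end{gather*}
Then $\varphi_0''>0$ and $\varphi_j''<0$. Let $\psi_0$ be a cutoff with small support that equals $1$ near $y_0^*$. For $j\in\cJ$, let $\psi_j\in C_c^\infty(-2,21)$ equal $1$ on $[-1,20]$. Let $\chi\in C_c^\infty(1/2,2)$ equal $1$ near $1$. For a family $g=g_{\sigma,\mu}$ of functions of $x$, possibly depending on $z$ too, write
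\[
\mathcal F[g](\bx)=\iint e^{i\sigma(z-z_0)+i\mu u}\,\chi\Big(\frac\sigma\lambda\Big)\chi\Big(\frac{2\mu}{T\sigma}\Big)\,g_{\sigma,\mu}(x)\,d\sigma\,d\mu.
\]
With $\mathsf y_j=\sigma^{-2}B_j^\mu-\beta_j$, we set
\[
f=\mathcal F[\psi_0(\mathsf y_0)\delta_0],\qquad\bU(\beta,\cdot)=\mathcal F\Big[\prod_{j\in\cJ_0}\big(\psi_je^{i\sigma\varphi_j}\big)(\mathsf y_j)\,\delta_0\Big].
\]
The function $\bU$ is defined for all $\beta\in\RR^{m+1}$, and its $L^2$-norm grows at most polynomially in $\beta$ and $\lambda$.

Let $\beta$ be near $\beta^*$. Near $z=z_0$, the operator $L_\beta$ equals $L^\circ=B_0-(1-\beta_0)\partial_z^2$. By Hulanicki's theorem \cite{Hu}, the map $F\mapsto F(B_0)\delta_0$ is continuous from the Schwartz class of $\RR$ to that of $H_n$. By scaling, it follows that $\widehat f$ is a function of $(\sigma/\lambda,\xi/\lambda,\mu/(T\lambda))$ that is bounded in the Schwartz class, apart from the factor $e^{-i\sigma z_0}$. Hence
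\begin{equation}\label{eq:datanorm}
\|f\|_q\lesssim(\lambda^dT)^{1-1/q},\qquad1\leq q\leq2,
\end{equation}
and $f$ is negligible, with all its derivatives, outside any neighbourhood of $(z_0,0,0)$. The same holds for $\lambda^{-2l-l'}(1+L^\circ)^l(L^\circ)^{l'/2}f$, where $l\in\ZZ$ and $l'\in\{0,1\}$.

\begin{lem}\label{lem:wkb}
Let $U_\beta$ solve the wave equation for $L_\beta$ on $G$ with data $(f,-i\sqrt{L^\circ}f)$. For $\beta$ near $\beta^*$,
\[
\|U_\beta(t)-\bU(\beta,\cdot)\|_2\lesssim\lambda^{-1/2}(\lambda^dT)^{1/2}.
\]
\end{lem}

\begin{proof}
For $j\in\cJ$ and $|y|\leq21$, two steps of the scalar WKB construction give a function
\[
\Psi_j(z,\sigma,y)=\frac{1+\sigma^{-1}c_j(z,y)}{(1-a_j(z)y)^{1/4}}\exp\Big(i\sigma\int_{-\infty}^z\big(\sqrt{1-a_j(z')y}-1\big)\,dz'\Big)
\]
such that $(\partial_z^2+\sigma^2(1-a_jy))(e^{i\sigma z}\Psi_j)$ is $O(\sigma^{-1})$ and supported in $\supp a_j$. Here $c_j$ is smooth. It vanishes to the left of $\supp a_j$ and is independent of $z$ to the right of it. For $0\leq t'\leq t$ set
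\[
\tilde U(t')=\mathcal F\Big[\prod_{j\in\cJ}\Psi_j(z,\sigma,\mathsf y_j)\,e^{-it'\sigma\sqrt{1+\mathsf y_0}}\,\psi_0(\mathsf y_0)\delta_0\Big].
\]

Let $L'$ be obtained from \eqref{eq:Lbeta} by deleting the $a_j$ with $j\notin\cJ$. After the Fourier transform in $u$,
\[
L'-\sigma^2(1+\mathsf y_0)=-\frac{1-\beta_0}{1+\sum_{\cJ}\beta_ja_j}\Big(\partial_z^2+\sigma^2\Big(1-\sum_{\cJ}a_j\mathsf y_j\Big)\Big).
\]
When $z\in\supp a_j$, the factors of the product to the left of $\Psi_j$ equal the identity, and those to its right are locally independent of $z$. So $(\partial_{t'}^2+L')\tilde U$ involves only the WKB errors, and it vanishes for $z\notin[0,1]$. By the Minkowski and Cauchy--Schwarz inequalities in $\sigma$, its $L^2$-norm is $O(\lambda^{-1/2}\|f\|_2)$.

Next we locate $\tilde U$. For fixed $\mu$, expand each factor in the eigenprojections of $B_j^\mu$, which do not depend on $\sigma$. This gives polynomially many scalar oscillatory integrals in $\sigma$. The derivatives of their phases are
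\[
(1+O(\varepsilon_0))(z-z_0)-t'(1-\beta_0)(1+y)^{-1/2},\qquad y\in\supp\psi_0.
\]
By integration by parts, $\tilde U(t')$ is negligible, with its derivatives, outside any fixed neighbourhood of $\{|z-z_0-c_0t'|\leq c_0t'/10\}$. The same argument applies to $\bU(\beta,\cdot)$, with $t'=t$.

It follows that $(L_\beta-L')\tilde U$ is negligible, and that $\tilde U$ has the same initial data as $U_\beta$ up to negligible errors. By Duhamel's formula, $U_\beta(t)-\tilde U(t)$ satisfies the asserted bound. At time $t$, the set above lies to the right of $\supp a_j$ for all $j\in\cJ$. There $\Psi_j=e^{i\sigma\varphi_j}(1+O(\sigma^{-1}))$, independently of $z$. Also, $\psi_j(\mathsf y_j)$ is the identity on the eigenspaces of $B_0^\mu$ that occur. Plancherel's theorem in $z$ now gives the asserted bound for $\tilde U(t)-\bU(\beta,\cdot)$.
\end{proof}

\subsection{Decomposition into sheets}

For $\vartheta\in\RR^{m+1}$, indexed by $\cJ_0$, set
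\[
\cU(\vartheta)=\prod_{j\in\cJ_0}e^{i\vartheta_jP_j},\qquad\cG(\vartheta,x)=\tfrac18\big\langle i(\cU+I)(\cU-I)^{-1}x,x\big\rangle,
\]
the latter where $\cU-I$ is invertible. The function $\cG$ is real and $2\pi$-periodic in each $\vartheta_j$.

The Hamiltonian flow of $|P_j\zeta|^2/(2\mu)$ at time $\vartheta_j$ multiplies $\zeta$ by $e^{i\vartheta_jP_j}$ and fixes $\xi-\mu Jx/2$. The composition of these flows therefore maps $(0,\xi')$ to the point $(x,\xi)$ with $i\mu x=(\cU-I)\xi'$ and $2\xi=(\cU+I)\xi'$. The formula for the kernel of a metaplectic operator \cite[Chapter 4]{Fo} gives
\begin{equation}\label{eq:mehler}
\prod_{j\in\cJ_0}e^{-i\vartheta_jB_j^\mu/(2\mu)}\,\delta_0(x)=\frac{\varkappa\,\mu^n}{(2\pi)^n|\det_\CC(\cU-I)|}\,e^{2i\mu\cG(\vartheta,x)},
\end{equation}
where $\varkappa$ is locally constant and $|\varkappa|=1$. The following fact is proved in Section \ref{s:hessian}.

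\begin{lem}\label{lem:hessian}
There is a point $(\vartheta^*,\hat x^*)$ at which $\cU-I$ and $\partial_\vartheta^2\cG$ are invertible and $\partial_{\vartheta_j}\cG=-(\beta_j^*+y_j^*)$ for all $j\in\cJ_0$.
\end{lem}

Put $\theta_j^*=-\varphi_j'(y_j^*)$. For $\theta_j$ near $\theta_j^*$, let $\tilde\varphi_j(\theta_j)$ be the critical value of $y\mapsto\varphi_j(y)+\theta_jy$. Then $\tilde\varphi_j'(\theta_j^*)=y_j^*$ and $\tilde\varphi_j''(\theta_j^*)=-1/\varphi_j''(y_j^*)$. By Fourier inversion,
\[
\psi_j(y)e^{i\sigma\varphi_j(y)}=\int e^{-i\sigma\theta_jy}F_j(\theta_j,\sigma)\,d\theta_j.
\]
By stationary phase, near $\theta_j^*$ the function $F_j$ is $\sigma^{1/2}e^{i\sigma\tilde\varphi_j(\theta_j)}$ times an elliptic symbol of order $0$ in $\sigma$. We insert these formulas into $\bU$, and change variables by
\[
\mu=T\tau\sigma/2,\qquad\hat x=Tx,\qquad\hat u=Tu/2.
\]
For fixed $\hat x$, this displays $\bU$ as a Fourier integral in $(\beta,z,\hat u)$, with dual variables $(\sigma\theta,\sigma,\sigma\tau)$. By \eqref{eq:mehler}, its integrand is
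\[
\Lambda\,\lambda^{(m+1)/2}\,e^{i\sigma\Phi}\,b\;d\theta\,d\tau\,d\sigma,\qquad\Lambda=(T\lambda)^{n+1},
\]
where
\[
\Phi=z-z_0+\tau\hat u+\sum_{j\in\cJ_0}\big(\theta_j\beta_j+\tilde\varphi_j(\theta_j)\big)+\frac\tau T\,\cG(T\tau\theta,\hat x).
\]
This holds whenever, for some $\gamma\in\ZZ^{m+1}$, the point
\begin{equation}\label{eq:point}
(\sigma/\lambda,\ \tau,\ \theta,\ T\tau\theta-2\pi\gamma,\ \hat x)
\end{equation}
is near $(1,1,\theta^*,\vartheta^*,\hat x^*)$. The amplitude $b$ is a function of \eqref{eq:point} with bounded derivatives, and $|b|\simeq1$.

Let $\upsilon\geq0$ be a nonzero smooth function supported in a small neighbourhood of $(1,1,\theta^*,\vartheta^*,\hat x^*)$. Define $\bW_\gamma$ by multiplying the integrand by $\Lambda^{-1}$ and by $\upsilon$ evaluated at \eqref{eq:point}. Put $\bW=\sum_\gamma\bW_\gamma$.

The number of nonzero $\bW_\gamma$ is $\simeq T^{m+1}$, and their partial Fourier transforms have disjoint supports. The map $(\theta,\tau,\sigma)\mapsto(\sigma\theta,\sigma,\sigma\tau)$ has Jacobian $\sigma^{m+2}$. So Plancherel's theorem gives, for the measure $d\beta\,dz\,d\hat x\,d\hat u$,
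\begin{equation}\label{eq:pairing}
\|\bW\|_2^2=\sum_\gamma\|\bW_\gamma\|_2^2\simeq1,\qquad\langle\bU,\bW\rangle\simeq\Lambda.
\end{equation}

\begin{lem}\label{lem:sheets}
Let $\hat u^*=\sum_{j\in\cJ_0}\theta_j^*(\beta_j^*+y_j^*)$, and let $\mathcal Q$ be a small ball centred at $(\beta^*,\hat x^*,\hat u^*)$. If the support of $\upsilon$ is small enough, there are functions $z_\gamma$, bounded in $C^2$ on the double of $\mathcal Q$, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item We have $|\bW_\gamma|\lesssim T^{5/2}$. Outside
\[
E_\gamma=\{(\beta,\hat x,\hat u)\in\mathcal Q,\ |z-z_\gamma(\beta,\hat x,\hat u)|\leq T/\lambda\},
\]
we have $|\bW_\gamma|\lesssim_N\lambda^{-N}(1+|\beta|+|z|+|\hat u|)^{-N}$ for every $N$.
\item If $\gamma\neq\gamma'$, then $|E_\gamma\cap E_{\gamma'}|\lesssim T^4\lambda^{-2}$.
\end{enumerate}
\end{lem}

\begin{proof}
(i). In $\bW_\gamma$ we substitute $\theta=(2\pi\gamma+\vartheta)/(T\tau)$, which produces a factor $(T\tau)^{-m-1}$. We treat $\gamma/T$ and $1/T$ as parameters, close to $\theta^*/(2\pi)$ and $0$. By the periodicity of $\cG$, both $\Phi$ and
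\[
T\partial_{\vartheta_j}\Phi=\tau^{-1}\big(\beta_j+\tilde\varphi_j'(\theta_j)\big)+\tau\,\partial_{\vartheta_j}\cG(\vartheta,\hat x)
\]
are smooth in all variables and parameters. By Lemma \ref{lem:hessian}, $T\nabla_\vartheta\Phi$ vanishes at the base point and has invertible $\vartheta$-derivative there. We apply stationary phase in $\vartheta$ \cite[Theorem 7.7.6]{Ho}, with the large parameter $\sigma/T$. This gives a factor $(T/\sigma)^{(m+1)/2}$, and replaces $\Phi$ with its critical value $\Phi_1$, which is again smooth in all variables and parameters.

When the parameter $1/T$ is $0$, the last term of $\Phi$ disappears and $\theta=2\pi\tau^{-1}(\gamma/T)$. So at the base point $\partial_\tau\Phi_1=0$ and
\[
\partial_\tau^2\Phi_1=\sum_{j\in\cJ_0}\Big(2\theta_j^*(\beta_j^*+y_j^*)-\frac{(\theta_j^*)^2}{\varphi_j''(y_j^*)}\Big).
\]
The term $j=0$ equals $-(1-\beta_0^*)c_0t=-\frac32(1-\beta_0^*)2^{-j_0}$. For $j\in\cJ$, the Cauchy--Schwarz inequality gives
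\[
\frac{\varphi_j'(y)^2}{|\varphi_j''(y)|}\leq\int_{\supp a_j}\sqrt{1-a_jy}\,dz.
\]
Since $\varepsilon_0$ is small, the $j$th term has modulus at most $3|\supp a_j|$. These terms add up to at most $\frac352^{-j_0}$. Hence $\partial_\tau^2\Phi_1\neq0$.

Stationary phase in $\tau$ now gives a factor $\sigma^{-1/2}$ and a phase $\sigma(z-z_\gamma)$, which defines $z_\gamma$. The remaining amplitude is a symbol in $\sigma\simeq\lambda$. Integrating in $\sigma$ we obtain, over $\mathcal Q$,
\[
|\bW_\gamma|\lesssim_N\lambda^{1/2}T^{-(m+1)/2}(1+\lambda|z-z_\gamma|)^{-N}=T^{5/2}(1+\lambda|z-z_\gamma|)^{-N}.
\]
If $(\beta,\hat x,\hat u)\notin\mathcal Q$ and $\supp\upsilon$ is small, then $|T\nabla_\vartheta\Phi|+|\partial_\tau\Phi|\gtrsim1+|\beta|+|\hat u|$ on the support of the amplitude. Integration by parts, also in $\sigma$ when $z$ is large, then gives the stated decay.

(ii). The gradient of $z_\gamma$ in $(\beta,\hat u)$ is $-(\theta,\tau)$, evaluated at the critical point. There $|T\tau\theta-2\pi\gamma-\vartheta^*|\leq1$. Hence $|\nabla(z_\gamma-z_{\gamma'})|\gtrsim1/T$. Cover $\mathcal Q$ by boundedly overlapping balls of radius $c/T$. On each of them, a fixed directional derivative of $z_\gamma-z_{\gamma'}$ has modulus $\gtrsim1/T$. So the set $\{|z_\gamma-z_{\gamma'}|\leq2T/\lambda\}$ occupies a fraction $O(T^3/\lambda)$ of each ball. Integration in $z$ gives (ii).
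\end{proof}

\subsection{The lower bound}

\begin{proof}[Proof of Proposition \ref{prp:lower}]
Take $\mathcal Q$ so small that the corresponding $\beta$ belong to $\mathcal O$ and Lemma \ref{lem:wkb} applies to them. Let $E$ be the set of points that lie in exactly one $E_\gamma$. By Lemma \ref{lem:sheets}, $|\bW|\lesssim T^{5/2}$ on $E$. Using the orthogonality in \eqref{eq:pairing}, we find, up to $O(\lambda^{-\infty})$,
\begin{align*}
\|\bW\|_{L^2(E^c)}^2&=\sum_\gamma\big(\|\bW_\gamma\|_{L^2(E_\gamma)}^2-\|\bW_\gamma\|_{L^2(E\cap E_\gamma)}^2\big)\\
&\lesssim T^5\sum_{\gamma\neq\gamma'}|E_\gamma\cap E_{\gamma'}|\lesssim T^{2m+11}\lambda^{-2}=T^{-1}.
\end{align*}

For the measure $dz\,d\hat x\,d\hat u$ and these $\beta$, the bound \eqref{eq:datanorm} gives $\|\bU(\beta,\cdot)\|_2\lesssim\Lambda$. The error in Lemma \ref{lem:wkb} is $O(\lambda^{-1/2}\Lambda)$. The other values of $\beta$ contribute $O(\lambda^{-\infty})$ to $\langle\bU,\bW\rangle$. So \eqref{eq:pairing} yields
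\[
\Lambda\lesssim T^{5/2}\int_E|U_\beta(t)|\,d\beta\,dz\,d\hat x\,d\hat u+T^{-1/2}\Lambda.
\]
We return to the original variables. For each large $T$, there is then $\beta\in\mathcal O$ with
\begin{equation}\label{eq:L1lower}
\|U_\beta(t)\|_{L^1(\{|\bx|\leq2\})}\gtrsim T^{-5/2}\,T^{-2n-1}\Lambda=\lambda^{d/2}T^{-n-5/2}.
\end{equation}

Let $\Theta_0$ be a cutoff to a small neighbourhood of $(z_0,0,0)$ in which $L_\beta=L^\circ$, equal to $1$ near that point. Replace the data of $U_\beta$ by
\[
\Theta_0f\qquad\text{and}\qquad(1+L^\circ)(\Theta_0f_1),\quad\text{where }f_1=-i(1+L^\circ)^{-1}\sqrt{L^\circ}f.
\]
This is a negligible change, so \eqref{eq:L1lower} persists. By finite propagation speed, the new solution is also a solution $U$ for $\opL_\beta$ on $M$ up to time $t$.

Recall the moment inequality for the generator of the heat semigroup:
\[
\|(1+\opL_\beta)^\alpha g\|_p\lesssim\|g\|_p^{1-\alpha/l}\,\|(1+\opL_\beta)^lg\|_p^{\alpha/l},\qquad0\leq\alpha\leq l\in\NN.
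\]
We apply it to $\Theta_0f$ and $\Theta_0f_1$. By \eqref{eq:datanorm} and the remarks after it,
\[
\|U(0)\|_{L^p_s}+\|\partial_tU(0)\|_{L^p_{s-1}}\lesssim\lambda^s(\lambda^dT)^{1-1/p}.
\]
So \eqref{eq:weak} and \eqref{eq:L1lower} would imply
\[
\lambda^{d(1/p-1/2)-s}\lesssim T^{n+3}=\lambda^{(n+3)/(m+6)}.
\]
If $m$ was chosen large enough, this is false as $\lambda\to\infty$.
\end{proof}

\section{Proof of the main results}\label{s:proofs}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
The sum \eqref{eq:split} has $O(\log\lambda)$ terms. Propositions \ref{prp:elliptic} and \ref{prp:tube} therefore give $\cN(f)\lessapprox\lambda^{d/2}$ for every $\opL$.

In case (ii), we use Proposition \ref{prp:packets} for $T\leq\lambda^{1/2-\delta}$. For larger $T$, Proposition \ref{prp:tube} gives $\cN(f_T)\lessapprox\lambda^{(d-1)/2+\delta}$, since $n\geq1$. As $\delta$ is arbitrary, $\cN(f)\lessapprox\lambda^{(d-1)/2}$.

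In both cases, Proposition \ref{prp:reduction} yields \eqref{eq:sploc} for $p=1$. The other values of $p$ follow by interpolation with $p=2$ and duality.

The estimate \eqref{eq:cauchy} is equivalent to the $L^p$-boundedness of
\begin{equation}\label{eq:ops}
\cos(t\sqrt\opL)(1+\opL)^{-s/2}\qquad\text{and}\qquad\frac{\sin(t\sqrt\opL)}{\sqrt\opL}(1+\opL)^{(1-s)/2}.
\end{equation}
Decompose these operators dyadically in $\sqrt\opL$. The low-frequency part is bounded by \eqref{eq:fc}. If \eqref{eq:sploc} holds with an exponent $s'<s$, then, again by \eqref{eq:fc}, the $j$th piece has norm $O(2^{j(s'-s)})$. These bounds are summable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Let $t,p,s$ be rational numbers as in Proposition \ref{prp:lower}, and let $C\in\NN$. If $g\in C^\infty(M)$ and $F$ is continuous with polynomial growth, then $\beta\mapsto F(\opL_\beta)g$ is continuous in $L^2(M)$. This follows from strong resolvent convergence and the uniform bounds for $\|\opL_\beta^Ng\|_2$. As $p\leq2$, both sides of \eqref{eq:weak} are continuous in $\beta$ for fixed smooth data.

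So the set of $\beta\in\mathcal P$ for which \eqref{eq:weak} holds for all smooth solutions is closed. By Proposition \ref{prp:lower}, it has empty interior. By Baire's theorem, some $\beta$ lies in none of these countably many sets. We take $\opL=\opL_\beta$.

Suppose that \eqref{eq:cauchy} held for a rational $t\in(0,1)$, some $p<2$ and some $s<d(1/p-1/2)$. Since $M$ is compact, \eqref{eq:weak} would hold too. It would remain true after increasing $p$ and $s$ slightly to rational values, which is a contradiction. The case $p>2$ follows by duality, because the operators \eqref{eq:ops} are self-adjoint.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The upper bounds are contained in Theorem \ref{thm:upper}, since every $\opL$ is nonresonant when $d=4$. The lower bound $(d-1)/2$ is \cite[Theorem 1.1]{MMNG}. We saw above that \eqref{eq:sploc} implies \eqref{eq:cauchy} with any larger $s$. Hence the operator of Theorem \ref{thm:lower} satisfies $\Wthr(\opL)\geq d/2$.
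\end{proof}

\section{Nondegeneracy of the Hessian}\label{s:hessian}

\begin{proof}[Proof of Lemma \ref{lem:hessian}]
Take $\vartheta_j^*=0$ for $j\in\cJ$, and take $\vartheta_0^*$ close to $\pi$ but different from it. Then $c=\cot(\vartheta_0^*/2)$ is small and nonzero, and $\cU(\vartheta^*)-I$ is invertible. By the Baker--Campbell--Hausdorff formula, $\cU(\vartheta^*+\eta)=e^{i(\vartheta_0^*+K)}$, where
\[
K=\sum_{j\in\cJ_0}\eta_jP_j+\frac i2\sum_{j<l}\eta_j\eta_l[P_j,P_l]+O(|\eta|^3).
\]
Consequently
\[
i(\cU+I)(\cU-I)^{-1}=\cot\frac{\vartheta_0^*+K}2=c-\frac{1+c^2}2K+\frac{c(1+c^2)}4K^2+O(|\eta|^3).
\]
Let $e=(1,0,\dots,0)$. For $j,l\in\cJ$ we have $P_je=\frac12(1,i^j,0,\dots,0)$, and the Hermitian product of $[P_j,P_l]e$ with $e$ is $\frac i2\sin\frac{\pi(l-j)}2$.

The linear part of $\eta\mapsto\cG(\vartheta^*+\eta,e)$ is therefore
\[
-\frac{1+c^2}{16}\Big(\eta_0+\frac12\sum_{j\in\cJ}\eta_j\Big).
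\]
Since $\beta_j^*+y_j^*=\frac12(\beta_0^*+y_0^*)>0$ for $j\in\cJ$, a suitable positive multiple $\hat x^*$ of $e$ has the required gradient.

The quadratic part is $(1+c^2)/128$ times
\[
\sum_{j,l\in\cJ}\sin\frac{\pi|j-l|}2\,\eta_j\eta_l+c\Big|\sum_{j\in\cJ}i^j\eta_j\Big|^2+c\Big(2\eta_0+\sum_{j\in\cJ}\eta_j\Big)^2.
\]
Only the last term contains $\eta_0$. So for small $c\neq0$ this form is nondegenerate, provided that the matrix $(\sin\frac{\pi|j-l|}2)_{j,l\in\cJ}$ is invertible.

Let $(\eta_j)_{j\in\cJ}$ lie in the kernel of this matrix, and set
\[
g(j)=\sum_{l\in\cJ}\sin\frac{\pi|j-l|}2\,\eta_l,\qquad j\in\ZZ.
\]
Then $g$ vanishes on $\cJ$, and $g(j+1)+g(j-1)=2\eta_j$ for $j\in\cJ$. Hence $\eta_j=0$ except possibly at the two endpoints of $\cJ$. At either endpoint, the equation $g=0$ now says that $\sin\frac{\pi(m-1)}2$ times the value of $\eta$ at the other endpoint is zero. As $m$ is even, $\eta=0$.
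\end{proof}

\end{document}
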